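\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\tf}{\mathtt{f}}
\newcommand{\tv}{\mathtt{v}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\begin{document}
\title{Intersections of the Ekedahl-Oort and Newton strata of $\mathcal{A}_g$ in fixed $a$-number}
\author{Claude}
\date{Autonomous unpublished manuscript}

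\begin{abstract}
The Ekedahl-Oort and Newton stratifications of $\Ag$ sort principally polarised abelian varieties in characteristic $p$ by their $p$-torsion and by the isogeny class of their $p$-divisible group. Their non-empty intersections have been listed for $g\le 5$ and, in every dimension, for $a$-number one. We prove that for each $a$-number a single finite table decides all intersections, in all dimensions and characteristics at once. We compute this table for $a$-number two, and we find all intersections for an infinite family of strata of each $a$-number. The proofs turn the problem into one about Newton polygons of Hermitian determinants over $\C[[x,y]]$.
\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$, and let $\Ag$ be the moduli space of $g$-dimensional principally polarised abelian varieties over $k$. The isomorphism class of the $p$-torsion cuts $\Ag$ into the \emph{Ekedahl-Oort strata} $S_\varphi$. The isogeny class of the $p$-divisible group cuts it into the \emph{Newton strata} $\NN(\xi)$. To ask when $S_\varphi\cap\NN(\xi)\neq\emptyset$ is to ask exactly what the $p$-torsion of an abelian variety says about its Newton polygon.

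The extremes are understood. Harashita \cite{Har} found the lowest Newton polygon on each $S_\varphi$, and Viehmann \cite{Vie} described the highest. The strata meeting the supersingular locus are given by a theorem of G\"ortz, He and Nie \cite{GHN}, and by recent explicit rules of Muller \cite{Mul} and Shimada \cite{Shi}. For special classes of strata every polygon between the extremes occurs \cite{MV,SSY}, but in general there are gaps. Groen, Lupoian and Parker \cite{GLP} met one when they tabulated all intersections for $g=5$; the case $g=4$ is in \cite{IKY}. He's reduction method \cite{He14} decides any one pair $(\varphi,\xi)$, by a recursion in an affine Weyl group that grows with $g$. In contrast, for $a$-number one, Oort's Cayley--Hamilton method \cite{Oort00} gives an answer that is uniform in $g$: every polygon of the right $p$-rank occurs. In this paper we show that a uniform answer exists for every $a$-number.

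\subsection{Main Results}
Splitting off the ordinary part preserves the $a$-number and reduces the question to $p$-rank zero \cite[\S4.1]{GLP}. \emph{All strata below have $p$-rank zero.}

A stratum $S_\varphi$ of $a$-number $a$ is determined by two data (see Section~\ref{sec:strata}). One is a partition $\lambda_1\ge\dots\ge\lambda_a\ge1$ of $g$, the Jordan type of the Cartier operator. The other is its \emph{shape}, which takes finitely many values for given $a$. Put $\lambda_{a+1}=0$ and $H_j=\sum_{j<i\le a}\lambda_i$. We draw a Newton polygon $\xi$, which runs from $(0,0)$ to $(2g,g)$, as the convex region
\[
\Gamma(\xi)=\{(g-u+\xi(u),\,\xi(u)) : 0\le u\le 2g\}+\mathbb{R}_{\ge0}^2 .
\]

\begin{defn}
For an integer $c\ge1$, the \emph{$c$-profile} of $(\varphi,\xi)$ records:
\begin{itemize}
\item[(i)] the shape of $\varphi$;
\item[(ii)] the numbers $\min(\lambda_i-\lambda_{i+1},\,c)$ for $1\le i\le a$;
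\item[(iii)] for each lattice point $(H_j+n,\,j)$ with $1\le j\le c$ and $|n|\le c$, whether it lies outside $\Gamma(\xi)$, is a vertex of $\Gamma(\xi)$, or neither.
\end{itemize}
\end{defn}

For given $a$ and $c$ there are only finitely many $c$-profiles.

\begin{thm}\label{thm:main}
For every $a\ge1$ there is an integer $c=c(a)$ with the following property. For $S_\varphi\subset\Ag$ of $a$-number $a$, whether $S_\varphi\cap\NN(\xi)$ is non-empty depends only on the $c$-profile of $(\varphi,\xi)$, and not otherwise on $\varphi$, $\xi$, $g$ or $p$.
\end{thm}

Thus, for each $a$, the intersections in finitely many dimensions determine those in all dimensions. Also, two polygons that agree up to height $c(a)+1$ occur on the same strata of $a$-number $a$, however they differ higher up. The proof is by compactness and gives no bound for $c(a)$ when $a\ge3$.

For $a=2$ we compute the table, which shows that $c(2)=4$ works. The strata of $a$-number two are given by the sequences $\varphi_d$, $1\le d\le g-1$, where $\varphi_d(i)=i-1$ for $1\le i\le g-d$ and $\varphi_d(i)=i-2$ for $i>g-d$. Put $\ell=g-\lceil d/2\rceil$ and consider the conditions
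\begin{itemize}
\item[(A)] $(g-1,2)$ is a break point of $\xi$, and $\xi(\ell-1)>1$;
\item[(B)] $(g-1,3)$ is a break point of $\xi$, and $\xi(\ell-2)>1$.
\end{itemize}

\begin{thm}\label{thm:two}
For all $g\ge3$, the intersections in $a$-number two are those of Table~\ref{tab:two}.
\end{thm}

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|}
\hline
$d$ & $\xi$ such that $S_{\varphi_d}\cap\NN(\xi)\ne\emptyset$\\ \hline
$d=1$ & $[g-1,1]+[1,g-1]$\\ \hline
$d=2$, or $d\ge3$ odd & first slope $\ge1/\ell$\\ \hline
$d$ even, $4\le d<g-1$ & first slope $\ge1/\ell$, and (A) fails\\ \hline
$d$ even, $4\le d=g-1$ & first slope $\ge1/\ell$, and (B) fails\\ \hline
\end{tabular}
\medskip
\caption{Intersections in $a$-number $2$ and $p$-rank $0$.}\label{tab:two}
\end{table}

Exception (A) first appears for $g=6$, and (B) for $g=9$. The first of these empty intersections is caused by the polarisation alone.

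\begin{cor}\label{cor:pol}
There are abelian sixfolds over $k$ with $p$-torsion group scheme of type $(0,1,1,2,3,4)$ and Newton polygon $[3,2]+[1,1]+[2,3]$. None of them has a principal polarisation.
\end{cor}

Finally, Oort's result for $a=1$ extends to an infinite family of each $a$-number.

\begin{thm}\label{thm:family}
Let $\lambda_1\ge\dots\ge\lambda_a\ge2$, and put $\xi_\lambda=\sum_i([\lambda_i-1,1]+[1,\lambda_i-1])$. If a stratum with partition $\lambda$ meets $\NN(\xi)$, then $\xi$ lies on or above $\xi_\lambda$. The stratum with Kraft words $\tf^{\lambda_i}\tv^{\lambda_{a+1-i}}$, $1\le i\le a$, meets $\NN(\xi)$ for every such $\xi$.
\end{thm}

\subsection{Methodology}
The main difficulty is that the rank $2g$ is unbounded. Our strategy is as follows.
\begin{itemize}
\item[1.] Following He's comparison of $\sigma$-conjugacy with ordinary conjugacy \cite{He23}, we replace $F$ and $V$ by commuting variables $x$ and $y$.
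\item[2.] We present the resulting module by a \emph{Hermitian matrix} of size $a$ over $\C[[x,y]]$, adapting the standard construction of symmetric determinantal representations \cite{Bea}. The matrix modulo $xy$ gives $\varphi$, and its determinant gives $\xi$. Solving for the determinant by hand proves Theorems~\ref{thm:two} and~\ref{thm:family}.
\item[3.] For Theorem~\ref{thm:main} we let $g\to\infty$ and take a \emph{limit} of solutions. The limit satisfies infinitely many equations. After modifying it, we show that these are independent up to a bounded error.
\item[4.] Beyond some finite set, each further equation then lowers the dimension, and this produces all nearby Newton polygons. The step is modelled on the use of purity in \cite{MV}.
\end{itemize}

\subsection{Outline}
Section~\ref{sec:strata} fixes notation and Section~\ref{sec:tools} proves the determinantal criterion. Section~\ref{sec:explicit} contains the explicit results. Section~\ref{sec:dim} gives the dimension estimates, and Section~\ref{sec:proof} deduces Theorem~\ref{thm:main}.

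\section{Stratifications of $\Ag$}\label{sec:strata}

\subsection{Newton stratification}
We write $[m,n]$ for a segment of width $m+n$ and slope $n/(m+n)$. It becomes a side of $\Gamma(\xi)$ with vector $(-m,n)$. The vertices of $\Gamma(\xi)$ are $(g,0)$, $(0,g)$ and the images of the break points. Since $\xi$ is symmetric, $\Gamma(\xi)$ is symmetric in the diagonal.

Put $R=\C[[x,y]]$, with maximal ideal $\mm$, and put $t=xy$, $s=x+y$. For $0\ne f\in R$, let $\Gamma(f)$ be the convex hull of the quadrants $(i,j)+\mathbb{R}^2_{\ge0}$ for which $x^iy^j$ occurs in $f$. Let $f\mapsto\bar f$ be the $\C$-linear involution exchanging $x$ and $y$. Its ring of invariants is $R^+=\C[[s,t]]$. For a matrix $B$ put $B^*=\bar B^T$, and call $B$ \emph{Hermitian} if $B^*=B$.

\subsection{Ekedahl-Oort stratification}
We refer to \cite{Oort01}. An elementary sequence $\varphi$ extends to a final sequence $\psi$ on $\{0,\dots,2g\}$ by $\psi(2g-i)=g-i+\varphi(i)$. A principally quasi-polarised Dieudonn\'e module $M$ has sequence $\varphi$ if and only if $M/pM$ has a \emph{final filtration}: a complete self-dual flag $N_\bullet$ with
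\begin{equation}\label{eq:final}
VN_i=N_{\psi(i)},\qquad F^{-1}N_i=N_{g+i-\psi(i)}.
\end{equation}

By \cite{Kraft}, $M/pM$ is a direct sum of modules attached to primitive cyclic words, its \emph{Kraft words}. The word $\tf^{m_1}\tv^{n_1}\cdots\tf^{m_r}\tv^{n_r}$ stands for the module with generators $e_i$, $i\in\mathbb{Z}/r$, and relations $F^{m_i}e_i=V^{n_i}e_{i+1}$. The words are the cycles, read backwards, of the permutation sending $i$ to $\psi(i)$ if $\psi(i)>\psi(i-1)$ (letter $\tv$), and to $g+i-\psi(i)$ otherwise (letter $\tf$).

Together the words contain $a$ maximal runs of $\tf$, of lengths $\lambda_1\ge\dots\ge\lambda_a$. By self-duality the runs of $\tv$ have the same lengths.

\begin{defn}
The \emph{shape} of $\varphi$ is the multiset of cyclic words obtained by replacing each maximal run $\tf^m$ or $\tv^m$ by a symbol $\tf_j$ or $\tv_j$, where $m$ is the $j$-th largest of the distinct parts of $\lambda$.
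\end{defn}

\begin{eg}\label{eg:two}
Let $\varphi=\varphi_d$, $r=g-d$ and $m=\lceil d/2\rceil$. The permutation lowers $i$ by $2$ for $r+1<i\le g$ and by $1$ for $1<i\le r$. It sends $1$ to $g+1$ and $r+1$ to $g+2$, and it commutes with $i\mapsto 2g+1-i$. So $\{1,\dots,g\}$ splits into two chains, starting at $g$ and $g-1$. The chain ending at $r+1$ has $m$ elements, and it starts at $g-1$ exactly when $d$ is even. It is followed by the mirror image of the chain starting at $g-1$. Hence $\lambda=(\ell,m)$. The words are $\tf^\ell\tv^m,\ \tf^m\tv^\ell$ for $d$ odd, and $\tf^\ell\tv^\ell,\ \tf^m\tv^m$ for $d$ even. In the even case $\ell>m$.
\end{eg}

\section{Intersection Tools}\label{sec:tools}

\subsection{Linear modules}
\begin{defn}
A \emph{linear module} is a free $\C[[t]]$-module $M$ of rank $2g$, with a perfect alternating form and endomorphisms $x,y$ such that $xy=yx=t$ and $\langle xu,v\rangle=\langle u,yv\rangle$. The slopes of its Newton polygon are the valuations of the eigenvalues of $x$.
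\end{defn}

On $M/tM$ the kernel of each of $x,y$ is the image of the other. So the construction of the canonical filtration in \cite{Oort01} applies with $x,y$ in place of $F,V$. It gives a self-dual flag, each graded piece of which is carried isomorphically to another by exactly one of $y$ and $x^{-1}$. This defines the elementary sequence $\varphi$ of $M$. By \cite{GP}, $M/tM$ is again a direct sum of modules attached to the Kraft words of $\varphi$. The only difference is that the monodromy around a word is now an invertible matrix that cannot be normalised to $1$.

The next result is a form of the main theorem of \cite{He23}. We include the proof.

\begin{prop}\label{prop:compare}
We have $S_\varphi\cap\NN(\xi)\neq\emptyset$ if and only if some linear module has elementary sequence $\varphi$ and Newton polygon $\xi$.
\end{prop}

\begin{proof}
Every principally quasi-polarised $p$-divisible group over $k$ comes from a point of $\Ag$ \cite[Proposition 5.3]{Har}. So we must compare Dieudonn\'e modules with linear modules.

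A linear module also has a final filtration. To build one, we need complete flags in the graded pieces of the canonical filtration that are compatible with the isomorphisms between them and with duality. For a pair of dual cycles of pieces, take a flag stable under the monodromy. For a self-dual cycle, going half way round identifies a piece with its dual, and we need a flag equal to its own dual. One exists because every automorphism of a general linear group fixes a Borel subgroup \cite[Theorem 7.2]{Ste}.

A complete self-dual flag $N_\bullet$ pulls back to a periodic lattice chain $M_\bullet$ with $M_{2g}=M$ and $M_0=tM$. Condition \eqref{eq:final} says that $yM_i+M_0=M_{\psi(i)}$ and $yM_i\cap M_0=M_{i-\psi(i)-g}$ for $0\le i\le 2g$. This prescribes exactly the relative position of $yM_\bullet$ and $M_\bullet$. The same holds for $V$. Thus there is an element $w_\varphi$ of the extended affine Weyl group of $\mathrm{GSp}_{2g}$ such that a module of either kind has sequence $\varphi$ if and only if the matrix of $x$, or of $F$, lies in the Iwahori double coset $Iw_\varphi I$ for some symplectic basis.

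Let $\mathcal P(w)$ be the set of Newton polygons on $IwI$. We show by induction on $\ell(w)$ that it is the same in both settings. Let $r$ be a simple reflection. If $\ell(rw)<\ell(w)$, then $IwI=IrI\cdot IrwI$, and ($\sigma$-)conjugation moves the first factor to the end. As in \cite[proof of Lemma 3.1]{He14}, this gives in both settings
\[
\mathcal P(w)=\mathcal P(rwr)\ \text{ if }\ell(rwr)=\ell(w),\qquad
\mathcal P(w)=\mathcal P(rw)\cup\mathcal P(rwr)\ \text{ if }\ell(rwr)<\ell(w).
\]
By a theorem of He and Nie \cite[Theorem 2.3]{He14}, simple conjugations that never increase length take $w$ to some $uw'$. Here $u$ lies in a finite standard parabolic subgroup $W_J$, the element $w'$ is minimal in $W_Jw'W_J$ and normalises $J$, and $\ell(w'^n)=n\ell(w')$ for all $n$. If the length drops on the way, we use induction. Otherwise $\mathcal P(w)=\mathcal P(uw')$. A product of $n$ elements of $Iuw'I$ lies in the parahoric double coset $P_Jw'^nP_J$. The Newton polygon is the limit of the normalised Hodge polygons of the iterates, so in both settings $\mathcal P(uw')$ consists of the polygon of $w'$ alone.
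\end{proof}

\subsection{Hermitian matrices}
\begin{lem}\label{lem:herm}
The linear modules of $p$-rank zero and $a$-number $a$ are exactly the cokernels of the Hermitian matrices $B\in M_a(\mm)$ with $\det B$ prime to $t$. The Newton polygon $\xi$ of $\coker B$ is given by $\Gamma(\xi)=\Gamma(\det B)$.
\end{lem}

\begin{proof}
Let $R'$ be the localisation of $R$ at the elements prime to $t$. Expand $r\in R'$ in $\C((x))[[t]]$ and in $\C((y))[[t]]$. Let $\rho(r)\in\C[[t]]$ be the coefficient of $x^0$ in the first expansion minus that of $y^0$ in the second. Then $\rho(R)=0$ and $\rho(\bar r)=-\rho(r)$.

An $R$-module $M$ is finite and free over $\C[[t]]$ if and only if $M=\coker B_0$ with $B_0$ square and $\det B_0$ prime to $t$. In that case $\Hom_R(M,R'/R)=R^aB_0^{-1}/R^a$, and $\rho$ induces an isomorphism
\[
\Hom_R(M,R'/R)\longrightarrow\Hom_{\C[[t]]}(M,\C[[t]]).
\]
Indeed, both sides are free, and modulo $t$ this is local duality for the node $\mathcal O=R/t$: the module $(\C((x))\times\C((y)))/\mathcal O$ is the injective hull of $\C$, and $\rho$ is non-zero on its socle.

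If $B$ is Hermitian, then $\langle u,v\rangle=\rho(v^*B^{-1}u)$ therefore makes $\coker B$ a linear module. Conversely, a linear module of $p$-rank zero is an $R$-module, with a minimal presentation $B_0\in M_a(\mm)$. Its form comes from a unique perfect Hermitian form with values in $R'/R$. Lift the Gram matrix to $G\in M_a(R')$; by averaging we may take $G$ Hermitian. The rows of $G$ generate $R^aB_0^{-1}/R^a$, so $G=UB_0^{-1}$ with $U\in\GL_a(R)$ by Nakayama's lemma. Then $B=G^{-1}=B_0U^{-1}$ is a Hermitian presentation.

Finally, $M[1/t]$ is filtered by the fields $(R/\varpi)[1/t]$, where $\varpi$ runs with multiplicity over the prime factors of $\det B$. Each $\Gamma(\varpi)$ has one compact side, say from $(m,0)$ to $(0,n)$. On this branch $x$ and $y$ have orders $n$ and $m$, so it contributes $m+n$ eigenvalues of valuation $n/(m+n)$. Now use that $\Gamma$ turns products into Minkowski sums.
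\end{proof}

A \emph{diagonal of type $\lambda$} is a matrix $\Pi=\diag(\pi_1,\dots,\pi_a)$, where $\pi_i\in\C[[x]]$ has order $\lambda_i$ and $\pi_i=\pi_j$ whenever $\lambda_i=\lambda_j$. We consider the matrices
\begin{equation}\label{eq:B}
B=\Pi h+(\Pi h)^*+tN,\qquad h\in\GL_a(\C),\quad N=N^*\in M_a(R).
\end{equation}

\begin{thm}\label{thm:det}
To each shape $\tau$ one can attach a constructible set $\mathcal H_\tau\subset\GL_a(\C)$ with the following property. Let $\varphi$ have shape $\tau$ and partition $\lambda$, and let $\Pi$ be any diagonal of type $\lambda$. Then the cokernel of \eqref{eq:B} has sequence $\varphi$ if and only if $h\in\mathcal H_\tau$. Moreover,
\[
S_\varphi\cap\NN(\xi)\ne\emptyset\iff \Gamma(\det B)=\Gamma(\xi)\text{ for some $h\in\mathcal H_\tau$ and some $N=N^*$.}
\]
\end{thm}

\begin{proof}
Let $B$ be as in Lemma~\ref{lem:herm}, with $M=\coker B$ of sequence $\varphi$. The matrix $Z=B(x,0)$ presents $M/yM$, so $Z=U_1\Pi U_2$ with $U_i\in\GL_a(\C[[x]])$. Replacing $B$ by $UBU^*$ replaces $Z$ by $U(x,0)\,Z\,U(0,x)^T$. Here $U(x,0)$ and $U(0,x)$ can be any invertible matrices with the same constant term. So we can arrange that $Z=\Pi h$ with $h$ constant, and then $B$ has the form \eqref{eq:B}.

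By Proposition~\ref{prop:compare} it remains to show that the shape of $\coker B$ depends only on $h$ and on which of the $\lambda_i$ are equal. The set $\mathcal H_\tau$ is then constructible, since for any one $\lambda$ it is given by rank conditions.

For $\mathbf h\in\GL_a(\C)^4$, let $K(\Pi,\mathbf h)$ be the cokernel of $h_1\Pi h_2+h_3\bar\Pi h_4$ over $\mathcal O=R/t$. These presentations are minimal. So $K(\Pi,\mathbf h)\cong K(\Pi,\mathbf h')$ if and only if the two matrices are equivalent under $\GL_a(\mathcal O)^2$. A matrix over $\mathcal O$ is a pair of matrices over $\C[[x]]$ and $\C[[y]]$ with equal constant terms. Hence this condition depends on $\Pi$ only through the group
\begin{equation}\label{eq:group}
\{(U(0),V(0)) : U,V\in\GL_a(\C[[x]]),\ U\Pi=\Pi V\}.
\end{equation}
This group consists of the pairs of a block lower and a block upper triangular matrix with the same diagonal blocks, the blocks being given by the equal parts of $\lambda$. A direct sum of word modules with run lengths $\lambda$ is of the form $K(\Pi,\mathbf h')$, for an $\mathbf h'$ that records its shape and monodromies. Changing $\Pi$ in that presentation, with the same equalities among the parts, does not change the shape.
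\end{proof}

\begin{eg}
The gap found in \cite{GLP} is visible at once. For $\varphi=(0,1,1,1,2)$ the words are $\tf^3\tv^3,\tf\tv,\tf\tv$. So $B$ is equivalent to $\diag(x^3+\epsilon y^3,\ x+yL)+tN'$ with $L\in\GL_2(\C)$. The quartic part of the determinant is a multiple of $xy\det(x+yL)$. Thus $x^2y^2$ cannot occur without $x^3y$, which excludes the slope $2/5$.
\end{eg}

\section{Explicit Hermitian matrices}\label{sec:explicit}

\subsection{General approach}
Given $\xi$, call the monomial $t^js^n$ \emph{allowed} if $(n+j,j)\in\Gamma(\xi)$, and a \emph{vertex} if this point is a vertex. The support of $t^js^n$ is the segment from $(n+j,j)$ to its mirror image. Looking at the least $j$ in each degree, we see that $f\in R^+$ has $\Gamma(f)=\Gamma(\xi)$ if and only if all its monomials are allowed and all vertices occur.

Now let $\varphi=\varphi_d$ and $m=\lceil d/2\rceil$, so that $g=\ell+m$. The first slope of $\xi$ is at least $1/\ell$ if and only if $(m,1)\notin\Gamma(\xi)$, that is, $\xi(\ell+1)>1$. Indeed, a first break point $(u,j)$ with $u>j\ell$ has $u\le g\le2\ell$, so $j=1$. Equivalently, all allowed monomials lie in the ideal $(s^g,ts^m,t^2)$.

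Suppose $d$ is even, and put $e=\ell-m\ge1$. Note that $e=1$ means $d=g-1$. By \eqref{eq:group}, the congruences $B\mapsto UBU^*$ can replace $h$ by $h_1hh_2$, for any upper triangular $h_1,h_2$ with equal diagonals. So we may assume that $h$ is the identity or antidiagonal, and Example~\ref{eg:two} rules out the latter. Thus the matrices to consider are
\[
B=\begin{pmatrix}s^\ell+t\alpha&tn\\ t\bar n&s^m+t\beta\end{pmatrix},\qquad \alpha,\beta\in R^+,\ n\in R.
\]
Their determinants have the form $f=s^g+ts^mu+t^2w$, with $u=\sum u_is^i\in\C[[s]]$ and $w\in R^+$. In particular the first slope is at least $1/\ell$. Prescribing $u$ amounts to taking $\alpha=u-\beta s^e+t\gamma$ with $\gamma\in R^+$. So a given $f$ occurs if and only if, for some $\beta,\gamma\in R^+$,
\begin{equation}\label{eq:theta}
\Theta=\beta u-\beta^2s^e+\gamma(s^m+t\beta)-w
\end{equation}
is a \emph{norm} $n\bar n$.

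A non-zero norm has even $\mm$-adic order. Every series in $t$ alone is a norm, since $t=x\bar x$ and units are squares. Call $\Theta$ \emph{good} if its initial form is prime to $x^2-y^2$. A good $\Theta$ is a norm: a self-conjugate branch is tangent to $x=\pm y$, so the prime factors of $\Theta$ come in conjugate pairs.

\subsection{Existence results}
\begin{proof}[Proof of Theorem~\ref{thm:family}]
The vertices of $\Gamma(\xi_\lambda)$ are among the points $(H_j+j,j)$, $0\le j\le a$, and their mirror images. Fix $j\ge1$ and give $x,y$ the weights $1,\lambda_j-1$. Then $t$ and all $y^{\lambda_i}$ have weight at least $\lambda_j$. So row $i$ of \eqref{eq:B} has weight at least $\min(\lambda_i,\lambda_j)$, and $\det B$ has weight at least $j\lambda_j+H_j$. These inequalities and their mirror images define $\Gamma(\xi_\lambda)$, which proves the first assertion. In other words, $\det B$ lies in the ideal $\mathfrak a=(t^js^{H_j}:0\le j\le a)$ of $R^+$.

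For the second assertion take $c_1,\dots,c_a\in R^+$. Let $T$ be the Toeplitz matrix with $T_{i,i+1}=1$, with $T_{ij}=c_{i-j+1}$ for $i\ge j$, and with zeros elsewhere. Put
\[
E=\diag(x^{\lambda_i}+y^{\lambda_{a+1-i}})+tT .
\]
Reversing the columns of $E$ gives a matrix \eqref{eq:B} with the required Kraft words. So $\det E\in\mathfrak a$, and $\det E\equiv s^g\bmod t$. Now $\det E$ is a sum over the partitions of $\{1,\dots,a\}$ into intervals. An interval of length $j\ge2$ contributes $(-1)^{j-1}t^jc_j$, and $\{i\}$ contributes $E_{ii}$. Hence
\[
\det E\equiv(-1)^{j-1}t^jc_j\sum_{I}\prod_{i\notin I}s^{\lambda_i}+(\text{terms involving only }c_1,\dots,c_{j-1})\pmod{t^{j+1}},
\]
where $I$ runs over the intervals of length $j$. The sum over $I$ has order $H_j$ in $s$, and $c_a$ enters $\det E$ only through the term $\pm t^ac_a$. Choosing $c_1,\dots,c_a$ in turn, we can make $\det E$ any element of $\mathfrak a$ congruent to $s^g$ modulo $t$. Take the sum of the vertices of $\xi$.
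\end{proof}

\begin{lem}\label{lem:exist}
For $d$ even, the intersections listed in Table~\ref{tab:two} are non-empty.
\end{lem}

\begin{proof}
Let $ts^mu+t^2w$ be the sum of all allowed monomials divisible by $t$, with algebraically independent coefficients. Let $\nu$ be the $\mm$-adic order of $w$, and write $w=w(0,t)+s\tilde w$. We choose $\beta,\gamma$ so that $\Theta$ is good or equals $-w(0,t)$.

If $m=1$, take $\beta=0$ and $\gamma=\tilde w$. If $\nu$ is even, then $t^{\nu/2}$ occurs in $w$, so $w$ is good; take $\beta=\gamma=0$. Now assume $m\ge2$ and $\nu$ odd.
\begin{enumerate}
\item If $u_0\ne0$, take $\beta=1$, $\gamma=0$. Then $\Theta$ is a unit.
\item If $u_0=0\ne u_1$, take $\gamma=0$ and solve $\beta u/s-\beta^2s^{e-1}=\tilde w$ by Hensel's lemma.
\item Let $u_0=u_1=0$ and $e\ge2$. Then $(m+2,1)\notin\Gamma(\xi)$. If $\nu=1$, then $(3,2)$ is a vertex, which is (A). So $\nu\ge3$. With $\beta=1$ and $\gamma$ a general constant, $\Theta$ is good of order $2$.
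\item Let $u_0=u_1=0\ne u_2$ and $e=1$. As $(2m,1)\in\Gamma(\xi)$, we have $m\ge3$. As $(m+2,1)$ is the midpoint of $(g,0)$ and $(3,2)$, we have $\nu\ge3$, so $\tilde w\in(s^2,t)$. The equation
\[
\beta'u/s^2-\beta'^2=s^{-2}\,\tilde w(s,-s^{m-1}/\beta')
\]
has a simple non-zero root modulo $s$, because $u_2$ is general. So it has a unit solution $\beta'\in\C[[s]]$. Then $s^{m-1}+t\beta'$ divides $\beta'u-\beta'^2s^2-\tilde w$. With $\beta=s\beta'$ and a suitable $\gamma$ we get $\Theta=-w(0,t)$.
\item Let $u_0=u_1=u_2=0$ and $e=1$. Then $(m+3,1)\notin\Gamma(\xi)$. As in (4), $m\ge4$ and $(5,2)\notin\Gamma(\xi)$. If $\nu=3$, then $(4,3)$ is a vertex, which is (B). So $\nu\ge5$. With $\beta=t$ and $\gamma$ a general constant, $\Theta$ is good of order $4$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Non-existence results}
\begin{lem}\label{lem:nonexist}
Let $d\ge4$ be even. If $d<g-1$ and \textup{(A)} holds, or if $d=g-1$ and \textup{(B)} holds, then $S_{\varphi_d}\cap\NN(\xi)=\emptyset$.
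\end{lem}

\begin{proof}
Let $f=s^g+ts^mu+t^2w$ have $\Gamma(f)=\Gamma(\xi)$. We show that $\Theta$ always has odd order.

In the first case $(3,2)$ is a vertex and $(m+2,1)\notin\Gamma(\xi)$. So $w$ has order $1$, while $u$, $s^e$ and $s^m+t\beta$ have order at least $2$. Thus $\Theta$ has order $1$.

In the second case $e=1$, the point $(4,3)$ is a vertex, and $(m+3,1)\notin\Gamma(\xi)$. So $m\ge4$, $s^3\mid u$, and $w\equiv\epsilon st\bmod\mm^4$ with $\epsilon\ne0$. If $\beta$ is a unit, then $\Theta$ has order $1$. Otherwise $\beta\equiv\beta_1s\bmod\mm^2$, and
\[
\Theta\equiv-\beta_1^2s^3+(\beta_1\gamma(0)-\epsilon)st\not\equiv0\pmod{\mm^4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
For $d=1$ the words $\tf^{g-1}\tv$, $\tf\tv^{g-1}$ are those of the minimal $p$-divisible group with polygon $[g-1,1]+[1,g-1]$, and a minimal group is determined by its $p$-torsion \cite{Oort05}. For odd $d\ge3$, apply Theorem~\ref{thm:family} with $\lambda=(\ell,m)$. For even $d$, apply Lemmas~\ref{lem:exist} and~\ref{lem:nonexist}.
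\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pol}]
Here $g=6$, $d=4$ and (A) holds, so there is no principally polarised example. On the other hand, the non-Hermitian matrix $\left(\begin{smallmatrix}s^4&t\\-st&s^2\end{smallmatrix}\right)$ has the right cokernel modulo $t$, and its determinant $s^6+st^2$ has the right polygon. The last two paragraphs of the proof of Proposition~\ref{prop:compare} apply unchanged to $\GL_{12}$. They give a $p$-divisible group with these two invariants. Its Newton polygon is symmetric, so it is isogenous to the $p$-divisible group of an abelian variety, and hence is the $p$-divisible group of one.
\end{proof}

\section{Dimension estimates}\label{sec:dim}

\subsection{Normalised coefficients}
Fix $h\in\GL_a(\C)$. For $z=(z_1,\dots,z_a)\in\C[[x]]^a$ with $z_a(0)=0$, put $\pi_i=z_i\cdots z_a$ and define $B$ by \eqref{eq:B}. We allow some $z_i$ to be zero. Write $Bh^{-1}=\Pi+yC$, and let $C_S$ be the principal submatrix on $S\subset\{1,\dots,a\}$. The coefficient of $y^j$ in $\det(Bh^{-1})$ is $\bigl(\prod_{i>j}\pi_i\bigr)q_j$, where
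\begin{equation}\label{eq:q}
q_j=\sum_{|S|\le j}w_{j,S}\,[y^{j-|S|}]\det C_S\ \in\C[[x]],\qquad
w_{j,S}=\prod_{r=1}^a z_r^{\,\min(j,r)-|S\cap\{1,\dots,r\}|}.
\end{equation}
Each coefficient of $q_j$ is a polynomial in finitely many coefficients of $z$ and $N$. If $\Pi$ has type $\lambda$, then, since $H_j$ is convex in $j$,
\begin{equation}\label{eq:mazur}
(i,j)\in\Gamma(\det B)\ \Longrightarrow\ i\ge H_j .
\end{equation}

We regard spaces of power series as affine spaces with countably many coordinates. Let $\EE$ be a finite family of polynomials vanishing at a point $P$. Its \emph{excess} at $P$ is $|\EE|$ minus the codimension at $P$ of its zero set. An infinite family has \emph{bounded excess} if the excesses of its finite subfamilies are bounded. We use three standard facts.
\begin{itemize}
\item[(E1)] Adding one equation raises the excess by $0$ or $1$.
\item[(E2)] Pulling back along an affine-linear map through $P$ does not lower the excess.
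\item[(E3)] If $\EE'$ factors through a coordinate projection, then the excess of $\EE'\cup\EE''$ is at most the excess of $\EE'$ plus the excess of $\EE''$ on the fibre through $P$.
\end{itemize}

\emph{For the rest of this section $z$ is fixed, with $z_b=0$ and $z_i\ne0$ for $i>b$, where $1\le b\le a$. The variable is $N$.} For $j\le b$, only the sets $S\subset\{1,\dots,b\}$ with $|S|=j$ contribute to \eqref{eq:q}. So $q_j=q_j(C^\flat)$ depends only on the upper left $b\times b$ block $C^\flat$ of $C(x,0)$, and hence only on $N$ modulo $t$. For $j\ge b$, only the sets $S\supset\{1,\dots,b\}$ contribute.

\subsection{Finitely many rows}
The next proof combines antidiagonal initial terms, as in \cite{Knu}, with dimension counts for jets, as in \cite{Mus}.

\begin{lem}\label{lem:rows}
Let $J$ be a finite set of positive integers, and suppose $q_j=0$ at $N$ for all $j\in J$. Then the coefficients of the series $q_j$, $j\in J$, have bounded excess at $N$.
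\end{lem}

\begin{proof}
Let $r\ge\max J$. By (E2) we may restrict to the matrices $B+P+P^*$, where
\[
P=x^{r+1}\sum_{l=1}^ry^lX^{(l)}h
\]
and the $X^{(l)}\in M_a(\C[[x]])$ are supported on the upper left $b\times b$ block. The term $P^*$ is divisible by $y^{r+1}$, so it does not affect $q_1,\dots,q_r$. These are therefore polynomials over $\C[[x]]$ in the entries $X^{(l)}_{\alpha\beta}$.

Give $X^{(l)}_{\alpha\beta}$ the index $\iota=\alpha+\beta-1+b(l-1)$. Rank monomials by largest degree, then by largest $\sum l$, then by smallest $\sum(\alpha+\beta)$, then by smallest $\sum\iota^2$. Put $n=\min(j,b)$. By \eqref{eq:q}, the first three criteria select from $q_j$ the terms
\[
\pm\epsilon_j\prod_{\alpha=1}^nX^{(l_\alpha)}_{\alpha,\sigma(\alpha)},\qquad \sigma\in S_n,\quad \sum l_\alpha=j,\quad
\epsilon_j=x^{n(r+1)}w_{j,\{1,\dots,n\}}\neq0 .
\]
For all of these $\sum\iota=nj$. Exactly one has every index equal to $j$, namely the one with $\sigma(\alpha)\equiv j+1-\alpha\bmod b$. So this is the leading term of $q_j$. The leading terms for different $j$ involve disjoint sets of variables.

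Choose positive integer weights that realise this ranking on the finitely many monomials present. Give each coefficient of $X^{(l)}_{\alpha\beta}$ the weight of that entry, and work modulo $x^m$. Passing to the parts of top weight can only raise the dimension of a zero set. So the codimension of $\{q_j\equiv0\bmod x^m,\ j\in J\}$ is at least that of the corresponding set for the leading terms. The latter is a finite union of linear spaces of codimension at least $\sum_{j\in J}(m-\ord\epsilon_j)$. Hence the excess is at most $\sum_j\ord\epsilon_j$ for every $m$.
\end{proof}

\subsection{Singular Hermitian matrices}
The bound just obtained grows with $J$. To treat all rows at once we must first move the point.

\begin{lem}\label{lem:corank}
Let $A\in M_b(\C((x)))$. Arbitrarily close to $A$ there is a matrix $A'$ of rank at least $b-1$ with $q_j(A')=q_j(A)$ for all $j\le b$. Given a row vector $\kappa\neq0$ with $\kappa A=0$, we may also require $\kappa A'=0$.
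\end{lem}

\begin{proof}
We use induction on $b$, for arbitrary $z_1,\dots,z_{b-1}$. We may assume that $b>1$, that $A$ is singular and that $\kappa$ is given. Scale $\kappa$ so that its last non-zero entry is $\kappa_r=1$. Let $U$ be the identity matrix with row $r$ replaced by $\kappa$. Let $V$ be obtained from $U$ by multiplying the entry $(r,i)$ by $z_i\cdots z_{r-1}$ for $i<r$.

Suppose for a moment that all $z_i\ne0$, and put $D=\diag(z_i\cdots z_{b-1})$. Then $V=D^{-1}UD$ and $q_j(A)=D_{11}\cdots D_{jj}\operatorname{tr}\bigwedge^j(AD^{-1})$. Hence $q_j(UAV^{-1})=q_j(A)$. This polynomial identity then holds for all $z$. So we may assume that $\kappa$ is the $r$-th basis vector and that row $r$ of $A$ is zero.

Delete row and column $r$ from $A$ to get $A''$. Let $q_j''$ be the functions for the sequence $z$ in which $z_{r-1}$ and $z_r$ are replaced by their product (if $r=1$ or $r=b$, omit the end term). Then $q_j(A)$ equals $q_j''(A'')$ for $j<r$, equals $z_r\cdots z_j\,q''_j(A'')$ for $r\le j<b$, and vanishes for $j=b$. By induction we can perturb $A''$ to have rank at least $b-2$ without changing these values. Then perturb the off-diagonal entries of column $r$ so that the rows other than row $r$ become independent.
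\end{proof}

Let $B$ be Hermitian with $\det B=0$. Choose a row vector $\kappa$ over $R$, with coprime entries, such that $\kappa B=0$. The kernel of $\kappa\colon R^a\to R$ is reflexive, hence free. Let the columns of the $a\times(a-1)$ matrix $Q$ be a basis. By the Hilbert--Burch theorem we may scale so that $\det(Q\,|\,w)=\kappa w$ for all $w$. Since $\kappa B=0$ and $B\kappa^*=0$, we get
\begin{equation}\label{eq:factor}
B=QB^\circ Q^*,\qquad \adj B=\det(B^\circ)\,\kappa^*\kappa,
\end{equation}
with $B^\circ\in M_{a-1}(R)$ Hermitian. Call $B$ \emph{reduced} if $\det B^\circ=t^\sigma\Delta$, with $\Delta\in R^+$ non-zero, square-free in $R$ and prime to $t$.

\begin{lem}\label{lem:reduced}
Every singular Hermitian $B$ is congruent modulo $t^2$ to a reduced one.
\end{lem}

\begin{proof}
Add $t^2\diag(\alpha_i)$ to $B^\circ$, with $\alpha_i\in\C$. Its $i$-th leading principal minor becomes $D_i=D'+\alpha_iD''$, where $D''=t^2D_{i-1}$ and $D'$ does not involve $\alpha_i$. Suppose that $D_{i-1}$ is non-zero and has no repeated prime factor other than $x,y$. We claim the same for $D_i$, for all but finitely many $\alpha_i$. This is clear if $D'/D''$ is constant. Otherwise a repeated factor divides the non-zero form $D'\,dD''-D''\,dD'$, so only finitely many primes can occur. Each prime other than $x,y$ occurs for at most one $\alpha_i$, since its square does not divide $D''$.
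\end{proof}

\begin{lem}\label{lem:move}
Suppose $\det B=0$ in \eqref{eq:B}. Then $N$ can be changed, keeping $\det B=0$ and the values of $q_1,\dots,q_b$, so that $B$ is reduced with $\sigma=b-1$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:reduced} we may assume that $B$ is reduced. From $\kappa(\Pi+yC)=0$ we get $\kappa(x,0)=(\kappa^\flat,0)$, where $\kappa^\flat\ne0$ has $b$ entries and $\kappa^\flat C^\flat=0$. Lemma~\ref{lem:corank} gives arbitrarily small $Y$ with $\kappa^\flat Y=0$, such that $C^\flat+Y$ has rank $b-1$ and the same $q_j$. Extend $Y$ by zeros to size $a$.

The maximal minors of $Q^*$ are coprime. So there is a matrix $T$ over $R$ such that $Q^*T$ is a scalar $\theta$ prime to $y$. The columns of $Yh$ are killed by $\kappa(x,0)$, so $Yh=(\theta\Delta Q)(x,0)\,Y'$ for a unique $Y'$ over $\C((x))$. Take $Y$ so small that $Y'$ has entries in $x^{\sigma+2}\C[[x]]$, and put
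\[
W=yt^{-\sigma}\,T\adj(B^\circ)\,Y',\qquad B'=(1+W)^*B(1+W).
\]
Then $B'$ is Hermitian and singular. Moreover $BW=y\theta\Delta QY'$ is divisible by $x^{\sigma+2}y$, and $W^*BW$ is divisible by $t^3$. So $B'$ has entries in $R$, with $B'\equiv B\bmod t$ and $B'\equiv B+yYh\bmod y^2$. Thus $B'$ has the form \eqref{eq:B}, with $C^\flat+Y$ in place of $C^\flat$.

Apply Lemma~\ref{lem:reduced} to $B'$ and rename the result $B$. Over $\C((x))[[y]]$, the lower right block of $\Pi+yC$, of size $a-b$, is invertible. Its Schur complement is $yC^\flat+O(y^2)$, and $C^\flat$ now has rank $b-1$. So the non-zero elementary divisors of $B$ are $1$, taken $a-b$ times, and $y$, taken $b-1$ times. By \eqref{eq:factor}, $\sigma=b-1$.
\end{proof}

\subsection{All rows}
\begin{prop}\label{prop:all}
Let $B$ be as in the conclusion of Lemma~\ref{lem:move}. On the space of Hermitian $P$, the coefficients of $x^iy^j$ in $\det(B+t^2P)$, for $i\ge j>b$, have bounded excess at $P=0$.
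\end{prop}

\begin{proof}
The coefficient of $y^j$ in $\det(B+t^2P)$ vanishes for $j<b$ because $\pi_b=0$, and for $j=b$ because $q_b=0$. By symmetry, $\Psi(P)=t^{-b-1}\det(B+t^2P)$ lies in $R^+$. Put $R_m=R^+/(R^+\cap\mm^m)$, which has dimension $\lfloor(m+1)^2/4\rfloor$. We must show that $Z_m=\{\Psi\in\mm^m\}$ has codimension at least $\dim R_m-O(1)$ at $0$, where $O(1)$ is independent of $m$.

Let $L$ and $\Psi_2$ be the linear and quadratic parts of $\Psi$, with values in $R_m$. The tangent cone of $Z_m$ at $0$ lies in
\[
K=\{P\in\ker L:\Psi_2(P)\in\operatorname{im}L\}.
\]
So it suffices to show that $K$ has codimension at least $\dim\coker L-O(1)$ in $\ker L$.

By \eqref{eq:factor}, $L(P)=\Delta\,\kappa P\kappa^*$. The elements $\kappa P\kappa^*$ are the invariants of the ideal $(\kappa_i\bar\kappa_j)_{i,j}$, which has finite colength. With $\mu$ the $\mm$-adic order of $\Delta$, this gives
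\begin{equation}\label{eq:coker}
\dim\coker L\le\dim R_m-\dim R_{m-\mu}+O(1)=\mu m/2+O(1).
\end{equation}
If $\mu=0$ we are done, so assume $\mu>0$.

Modulo each prime factor of $\Delta$, the vector $\kappa$ is non-zero, and $\adj B^\circ$ has rank one because $\Delta$ is square-free. So for general $u\in\C^{a-1}$ and $w\in\C^a$, both $\kappa w$ and $u^*\adj(B^\circ)u$ are prime to $\Delta$. For $v\in R$ put
\[
P_v=\bar v\,Quw^*+v\,wu^*Q^*\in\ker L .
\]
Then
\[
B+t^2P_v=(Q\,|\,w)\begin{pmatrix}B^\circ&t^2\bar vu\\ t^2vu^*&0\end{pmatrix}(Q\,|\,w)^* ,
\]
so $\Psi(P_v)=\vartheta v\bar v$ for a fixed $\vartheta\in R^+$ prime to $\Delta$.

If $P_v\in K$, then $\vartheta v\bar v\in(\Delta)+\mm^m$. On a branch $\varpi$ of $\Delta$ of multiplicity $\mu_\varpi$ this gives $\ord_\varpi v+\ord_{\bar\varpi}v\ge m\mu_\varpi-O(1)$. Summing over the branches,
\[
\sum_\varpi\ord_\varpi v\ge\mu m/2-O(1).
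\]
The ring $R/\Delta$ has finite codimension in its normalisation. So these $v$ lie in a finite union of linear spaces of codimension at least $\mu m/2-O(1)$. The codimension of $K$ in $\ker L$ is at least that of its preimage under the linear map $v\mapsto P_v$. Comparing with \eqref{eq:coker} completes the proof.
\end{proof}

\section{Intersections in fixed $a$-number}\label{sec:proof}

We now prove Theorem~\ref{thm:main}. By Theorem~\ref{thm:det}, the prime $p$ plays no role. Suppose that no $c$ works. Then for every $c$ there are pairs $(\varphi_c,\xi_c)$ and $(\varphi'_c,\xi'_c)$ of $a$-number $a$ with the same $c$-profile, such that the first intersection is non-empty and the second is empty. We will show that the second is non-empty for some $c$.

Pass to a subsequence along which, for each fixed $c_0$, the $c_0$-profile is eventually constant. Then the shape $\tau$ is eventually constant, and the gaps $\lambda_i-\lambda_{i+1}$ of both sequences tend to limits $\delta_i\in\mathbb{Z}_{\ge0}\cup\{\infty\}$. If all $\delta_i$ were finite, the two pairs would coincide for large $c$. So there is a largest $b$ with $\delta_b=\infty$. For $j\ge b$, the number $H_j$ is eventually constant.

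By \eqref{eq:mazur}, for each $j\ge1$ there is $n_j\in\mathbb{Z}_{\ge0}\cup\{\infty\}$ such that $(H_j+n,j)$ is eventually outside the region if and only if $n<n_j$. Call $j$ \emph{marked} if $n_j<\infty$ and $(H_j+n_j,j)$ is eventually a vertex. Since the profiles agree, these statements hold for both sequences.

\medskip\noindent\emph{Step 1: a limit solution.}
Consider the following conditions on $(z,h,N)$, where $x^\infty=0$:
\[
h\in\mathcal H_\tau,\qquad z_i=x^{\delta_i},\qquad \ord q_j\ge n_j,\ \text{ with equality if $j$ is marked}.
\]
These are countably many constructible conditions on countably many coefficients. Any finitely many of them are satisfied by the solution that Theorem~\ref{thm:det} gives for $(\varphi_c,\xi_c)$ and $\Pi=\diag(x^{\lambda_i})$, once $c$ is large. As $\C$ is algebraically closed and uncountable, they have a common solution $(z,h,N)$. We fix this $h$.

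\medskip\noindent\emph{Step 2: a family of bounded excess.}
We distinguish two cases.
\begin{itemize}
\item[(I)] Some $n_j$ with $j\ge b$ is finite. Then there is an $r$ such that $(r,r)\in\Gamma(\xi'_c)$ for all large $c$.
\item[(II)] We have $n_j=\infty$ for all $j\ge b$. Then $\det B=0$. Put $r=b$, and change $N$ as in Lemma~\ref{lem:move}. The conditions of Step 1 still hold.
\end{itemize}
Let $\mathcal X$ be the space of pairs $(z',N')$ with $N'$ Hermitian, $z_i'=z_i$ if $\delta_i<\infty$, and $z'_i\in x\C[[x]]$ if $\delta_i=\infty$. Let $\EE$ be the family of the following functions on $\mathcal X$:
\begin{itemize}
\item the coefficients $[x^n]z'_i$, for $\delta_i=\infty$ and $n\ge1$;
\item the coefficients $[x^n]q_j$, for $1\le j\le r$ and $0\le n<n_j$;
\item in case (II), the coefficients $[x^iy^j]\det B$, for $i\ge j>b$.
\end{itemize}
All of them vanish at $P=(z,N)$. We claim that $\EE$ has bounded excess at $P$. The functions of the first kind are coordinates, so by (E3) we may fix $z'=z$. Those of the second kind then have bounded excess, by Lemma~\ref{lem:rows} and (E1). In case (II) they depend only on $N'$ modulo $t$, so the claim follows from (E3) and Proposition~\ref{prop:all}.

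Choose a finite subfamily $\EE_0\subset\EE$ whose excess at $P$ is as large as possible.

\medskip\noindent\emph{Step 3: realising $(\varphi'_c,\xi'_c)$.}
Let $c$ be large. Write $\delta'_i$ and $H'_j$ for the gaps and tail sums of the partition of $\varphi'_c$, and put $\Gamma'=\Gamma(\xi'_c)$. Attach the lattice point $(H'_j+n,j)$ to $[x^n]q_j$, and the point $(i,j)$ to $[x^iy^j]\det B$. Let $\EE_c\subset\EE$ consist of the $[x^n]z_i'$ with $n<\delta'_i$ and of the functions whose point is outside $\Gamma'$. This family is finite. Each member of $\EE$ lies in $\EE_c$ for all large $c$, so we may assume $\EE_c\supset\EE_0$.

Let $Y$ be an irreducible component through $P$ of the zero set of $\EE_c$, of least codimension. By (E1), the excess of $\EE_c$ is already maximal. Hence no member of $\EE\setminus\EE_c$ vanishes identically on $Y$: adding it would raise the excess.

Consider a general point of $Y$. For $\delta_i=\infty$, the function $[x^{\delta'_i}]z_i'$ lies in $\EE\setminus\EE_c$. So every $z_i'$ has order exactly $\delta'_i$, and $\Pi$ is a diagonal whose type is the partition of $\varphi'_c$. We check that $\Gamma(\det B)=\Gamma'$. By symmetry it is enough to look at points $(i,j)$ with $i\ge j$, and the row $j=0$ is clear.

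First let $(i,j)$ be outside $\Gamma'$. Then $j\le r$, or we are in case (II). Either way the equations $\EE_c$ force the coefficient of $x^iy^j$ to vanish.

Next let $(i,j)$ be a vertex of $\Gamma'$; again $j\le r$ in case (I). If $j\le r$ and $n_j<\infty$, then $j$ is marked and $i=H_j'+n_j$. The function attached to $(i,j)$ is then non-zero at $P$. In all other cases that function lies in $\EE\setminus\EE_c$. So it is non-zero at a general point of $Y$, and $x^iy^j$ occurs in $\det B$.

Thus $\Gamma(\det B)=\Gamma(\xi'_c)$ with $h\in\mathcal H_\tau$. By Theorem~\ref{thm:det}, $S_{\varphi'_c}\cap\NN(\xi'_c)\neq\emptyset$. This contradiction proves Theorem~\ref{thm:main}.\qed

\end{document}
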